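\documentclass[a4paper,11pt]{article}
\usepackage[a4paper,hmargin=2.8cm,vmargin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\T}{\mathcal T}
\newcommand{\V}{\mathcal V}
\newcommand{\RR}{\mathcal R}
\newcommand{\EE}{\mathfrak E}
\newcommand{\x}{\mathsf x}
\newcommand{\Asym}{\mathsf E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\dg}{\dagger}
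\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\av}[1]{[\![#1]\!]}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\title{The conductivity matrix at a disordered\\ topological phase transition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider two-dimensional lattice electrons at a generic conical transition between two integer quantum Hall phases, in the presence of independent disorder of strength $\la$. No symmetry is assumed. Such disorder is a marginal perturbation of the Dirac point. We compute the whole Kubo conductivity matrix across the transition, non-perturbatively in the disorder, at imaginary frequencies $\eta$ down to $e^{-c/\la^2}$.

Up to an error that vanishes with $\la+\eta$, uniformly in this window, the conductivity is given by a universal crossover function. At the dressed critical point its antisymmetric part is a half-integer multiple of $e^2/h$, and the geometric mean of the eigenvalues of its symmetric part is $e^2/(16\hbar)$. The anisotropy of the symmetric part and the width of the transition are not universal: they drift with $\la^2\log(1/\eta)$, and we compute the leading coefficient of the drift.

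The proof combines a multiscale decomposition of the resolvent with concentration of measure, a Carleson measure estimate and a Ward identity.
\end{abstract}

\tableofcontents

\section{Introduction}

On a plateau of the integer quantum Hall effect the conductivity matrix is rigid. Its longitudinal part vanishes, and its transverse part is an integer multiple of $e^2/h$ that is insensitive to disorder \cite{TKNN,BES,AG} and to weak interactions \cite{HM,GMP17}. Much less is known at the transition between two plateaus. In a periodic system the gap generically closes at a conical crossing \cite{Dr}. Fabbri, Marcelli and Giuliani \cite{FMG} determined the conductivity at such a transition for a general class of periodic, non-interacting models, extending the result of \cite{MPP} on the longitudinal part. For one cone, in units $e^2/\hbar=1$, their formula is
\begin{equation}\label{clean}
\sigma=\frac{\sigma^++\sigma^-}{2}\,\Asym+\frac1{16}\,\frac{A^TA}{|\det A|},\qquad \Asym=\begin{pmatrix}0&1\\-1&0\end{pmatrix},
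\end{equation}
where $\sigma^\pm\in\frac1{2\pi}\mathbb Z$ are the Hall conductivities of the two phases and $A$ is the velocity matrix of the cone. For the Haldane model \cite{Ha}, these values are known to survive weak short-range interactions \cite{GJMP,GMP20,FGR}.

Both \cite{FGR} and \cite{FMG} close by asking what becomes of this picture in the presence of weak disorder. They propose to study the question order by order in renormalized perturbation theory, and \cite{FGR} regards a non-perturbative proof as out of reach of the existing methods. The obstacle is that independent disorder is \emph{marginal} at a two-dimensional Dirac point, whereas short-range interactions are irrelevant. The expansion in the disorder strength $\la$ is in effect an expansion in
\[
t=\la^2\log(1/\eta),
\]
where $\eta$ is the frequency. It has factorially many terms at each order, and there is no determinant bound to sum them. According to Ludwig, Fisher, Shankar and Grinstein \cite{LFSG}, generic disorder flows to strong coupling at a finite value of $t$, beyond which the Dirac description is lost. The natural domain of a disordered version of \eqref{clean} is therefore a window $\eta\ge e^{-c/\la^2}$.

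In this paper we prove such a formula in such a window. Informally, there are a critical mass $m_c$ and a critical chemical potential $\mu_c$ at which
\begin{equation}\label{informal}
\sigma(\eta)=\frac{\sigma^++\sigma^-}{2}\,\Asym+\frac1{16}\,Q_\eta+O\big((\la+\eta)^{1/200}\big),\qquad e^{-c/\la^2}\le\eta\le1,
\end{equation}
where $Q_\eta$ is a positive symmetric matrix with $\det Q_\eta=1$. More generally, Theorem \ref{thm:main} gives the entire crossover from one plateau to the other, in terms of two explicit functions of $(m-m_c)/\eta$.

The disorder does not simply average out in this window. Theorem \ref{thm:run} shows that it changes the cone by an amount proportional to $t$, which does not vanish as $\la\to0$ at fixed $t$. The question of universality thus has a two-sided answer. The half-integer and the number $1/16$ are universal, because the corrections of order $t$ cancel in them. The shape $Q_\eta$ is not universal, and in general it depends on the frequency. If the law of the disordered Hamiltonian has a discrete rotation symmetry, then the whole matrix is universal (Corollary \ref{cor:rot}).

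\medskip
To our knowledge, these are the first non-perturbative results that compute the critical conductivity with independent disorder on exponentially many scales. The closest earlier works are the following. Dirac fermions with chiral disorder were analyzed in renormalized perturbation theory in \cite{Ma13}. Constructive results are available for a hierarchical model of three-dimensional semimetals \cite{AFP} and for quasi-periodic disorder \cite{Ma20}, in both of which the disorder is irrelevant. For the weak random-bond Ising model, a classical relative of the random-mass Dirac operator, convergence of interfaces is obtained in \cite{OAI}. A weak-coupling regime like ours has been studied for the four-dimensional Anderson Hamiltonian, order by order in \cite{GR} and non-perturbatively, for small effective coupling, by Deng and Shen \cite{DS}. These last two works concern fluctuations of the Green function and are based on diagrammatic expansions.

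Our proof uses no diagrams. We integrate out momentum shells one at a time, by a Schur complement in the spirit of \cite{BCFS}. The effective potential on a given scale is a Lipschitz function of the disorder, with a Lipschitz constant controlled by $\ell^4$ norms of certain correctors. Concentration of measure then bounds the effective potential on an exponentially large torus. Sensitivity estimates of this kind are used in homogenization \cite{GO} and in the Anderson model \cite{BDH}. The main difficulty is that the correctors are products of about $\la^{-2}$ factors, each typically $1+O(\la)$. We show that the product is governed by a paraproduct, as in the $T(1)$ theorem \cite{DJ}, and that the associated Carleson norm is again a Lipschitz function of the disorder. This closes the induction over scales. To identify the Hall term we compare with the two neighboring insulators, an idea taken from \cite{FGR,FMG}.

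\paragraph{Outlook.}
We do not take $\eta\to0$ at fixed $\la$. For generic disorder that limit is expected to be governed by a different, strongly disordered fixed point \cite{LFSG}, about which we prove nothing. We also treat a single Fermi point, which is the generic case, and we do not include interactions. It would be interesting to derive the full one-loop flow in $t$, of which Theorem \ref{thm:run} gives the first term, and to reach $\eta=0$ when the disorder is marginally irrelevant.

\paragraph{Organization of the paper.}
Section \ref{sec:model} contains the definitions and the results, and Section \ref{sec:ex} two examples. Theorem \ref{thm:main} is proved in Section \ref{sec:proof} and Theorem \ref{thm:run} in Section \ref{sec:run}. Appendix \ref{app} contains three technical lemmas.

\section{The model and the main results}\label{sec:model}

Let $\Lambda\subset\mathbb R^2$ be a Bravais lattice with cell area $\mathsf a$. We work on $\ell^2(\Lambda;\mathbb C^M)$. The position operator $\x=(\x_1,\x_2)$ multiplies the $j$-th orbital of the cell $x$ by $x+\delta_j$. Let $H^0$ and $B$ be self-adjoint, translation-invariant operators of finite range. Their symbols are $\hat H^0(k)=\sum_xH^0(0,x)e^{ik\cdot x}$ and, likewise, $\hat B(k)$.

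We call \emph{cone} a real-linear map $h(k,m)$ from $\mathbb R^2\times\mathbb R$ to the Hermitian $2\times2$ matrices whose eigenvalues $E_\pm$ satisfy $\pm E_\pm\ge c_*(|k|+|m|)$ for some $c_*>0$. Write $h=d_0+d\cdot\vec\sigma$ in terms of Pauli matrices. Then $(k,m)\mapsto d$ is an isomorphism, so that $|d|^2=|A(k-mk_*)|^2+w^2m^2$ for some invertible $A$, some $k_*\in\mathbb R^2$ and some $w>0$. We set
\[
Q(h)=\frac{A^TA}{|\det A|},\qquad w(h)=w .
\]

\begin{assumption}\label{as:H}
The matrix $\hat H^0(k)$ is invertible except at one point $k_F$ of the Brillouin zone, where its kernel has dimension two. If $U_0:\mathbb C^2\to\mathbb C^M$ is an isometry onto this kernel, then
\[
h(k,m)=U_0^\dg\big(k\cdot\nabla\hat H^0(k_F)+m\hat B(k_F)\big)U_0
\]
is a cone.
\end{assumption}

This is the setting of \cite{FMG} with one Fermi point, for finite-range hoppings that are affine in $m$. The cone may be tilted and anisotropic. For small $m\ne0$ the operator $H^0+mB$ has a gap at zero energy. We denote by $\sigma^{\sgn m}\in\frac1{2\pi}\mathbb Z$ its Hall conductivity \cite{TKNN}.

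\begin{assumption}\label{as:V}
The disorder is $V=\sum_{x\in\Lambda}\sum_{a=1}^Rv_{x,a}\,b_{x,a}$, where $b_{x,a}$ is the translate by $x$ of a self-adjoint operator $b_a$ with finitely many non-zero entries. The vectors $v_x\in\mathbb R^R$ are independent, identically distributed, centered and bounded. Their law satisfies a logarithmic Sobolev inequality.
\end{assumption}

For instance, the $v_{x,a}$ may be independent and uniform in $[-1,1]$. Random potentials, random masses and random complex hoppings are all allowed, and so are correlations between them. The logarithmic Sobolev inequality enters only through the following consequence \cite{Le}: if $F$ is a $1$-Lipschitz function of finitely many $v_x$, for the Euclidean norm, then
\begin{equation}\label{herbst}
\PP(|F-\E F|>s)\le2e^{-cs^2},
\end{equation}
with $c$ independent of the number of variables. The Hamiltonian is
\[
H_{\la,m,\mu}=H^0+mB+\la V-\mu .
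\]
For a covariant random operator $O$ we let $\T(O)=\mathsf a^{-1}\E\tr O(0,0)$ be the trace per unit area, and $\partial_jO=i[O,\x_j]$.

\begin{definition}
Let $H=H_{\la,m,\mu}$, $P=1_{(-\infty,0]}(H)$ and $J_j=\partial_jH$. The \emph{Kubo conductivity} at imaginary frequency $\eta>0$ is the real matrix
\begin{equation}\label{kubo}
\sigma_{ij}(\eta)=\frac1\eta\Big[\T(P\,\partial_i\partial_jH)-i\int_{-\infty}^0du\,e^{\eta u}\,\T\big(P[J_i,e^{iHu}J_je^{-iHu}]\big)\Big].
\end{equation}
\end{definition}

This is the linear response, at zero temperature and in infinite volume, to an electric field switched on at rate $\eta$. It is the Wick rotation of the Euclidean difference quotient of \cite{FMG} at $p_0=-\eta$; compare Lemma \ref{lem:mats}. Finally, we define
\begin{equation}\label{scal}
\mathfrak s(y)=\frac1{8\pi}\Big(|y|+(1-y^2)\arctan\frac1{|y|}\Big),\qquad \mathfrak h(y)=y\arctan\frac1{|y|},
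\end{equation}
so that $\mathfrak s(0)=\frac1{16}$ and $\mathfrak h(0)=0$. For large $|y|$ one has $\mathfrak s=O(|y|^{-1})$ and $\mathfrak h=\sgn y+O(y^{-2})$. These are the familiar polarization functions of a free massive Dirac fermion in $2+1$ dimensions.

\begin{theorem}\label{thm:main}
Under Assumptions \ref{as:H} and \ref{as:V} there are $C,m_0,\eps_0>0$ with the following property. For $0<\eps\le\eps_0$ and $0<\la\le\la_0(\eps)$ there exist $m_c,\mu_c$, with $|m_c|+|\mu_c|\le C\la^2$, such that for every $\eta$ in the window
\begin{equation}\label{window}
e^{-\eps^4/(2\la^2)}\le\eta\le1
\end{equation}
there is a cone $h_\eta$, with $\|h_\eta-h\|\le C\eps$, for which the conductivity $\sigma(\eta;m)$ of $H_{\la,m_c+m,\mu_c}$ satisfies
\begin{equation}\label{main}
\Big|\sigma(\eta;m)-\mathfrak s(y)\,Q(h_\eta)-\Big(\frac{\sigma^++\sigma^-}2+\frac{\sigma^+-\sigma^-}2\,\mathfrak h(y)\Big)\Asym\Big|\le C(\la+\eta)^{1/200}
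\end{equation}
for all $|m|\le m_0$, where $y=2w(h_\eta)\,m/\eta$.
\end{theorem}

The second result describes the dressed cone. Let $\mathfrak v=\sum_av_{0,a}\sum_{x,x'}e^{ik_F\cdot(x'-x)}U_0^\dg b_a(x,x')U_0$ be the disorder projected on the Fermi point, and let $B_0=h(0,1)$. For a $2\times2$ matrix $Y$, define
\begin{equation}\label{Rdef}
\RR(Y)=\frac{\mathsf a}{(2\pi)^2}\int_{|k|=1}\E\big[\mathfrak v\,h(k,0)^{-1}\,Y\,h(k,0)^{-1}\,\mathfrak v\big]\,dk .
\end{equation}

\begin{theorem}\label{thm:run}
The cone in Theorem \ref{thm:main} can be chosen so that, with $t=\la^2\log(1/\eta)$ and for $|k|+|m|\le1$,
\[
\Big|h_\eta(k,m)-h(k,m)-t\Big(m\RR(B_0)-\tfrac12\{\RR(1),h(k,m)\}\Big)\Big|\le C\big(\eps t+\la^{1/2}\big).
\]
The constant $C$ does not depend on $\eps$.
\end{theorem}

\begin{remark}
Some comments follow.
\begin{enumerate}
\item At $m=0$, Eq.~\eqref{main} is \eqref{informal}. The proof also gives $|\sigma^+-\sigma^-|=\frac1{2\pi}$. Hence $\frac12(\sigma_{12}-\sigma_{21})$ is an odd multiple of $\frac1{4\pi}$, and the determinant of the symmetric part is $1/256$, both up to the error in \eqref{main}.
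\item Eliminating $y$, the Hall conductivity and the square root of this determinant trace out one and the same curve between the two plateaus, whatever the model and the disorder. The transition has width of order $\eta$ in $m$. This is the clean critical exponent $1$.
\item The parameters $m_c,\mu_c$ serve for the whole window. They are meaningful only up to its resolution $e^{-c/\la^2}$.
\item We have made no attempt to optimize the exponent $1/200$.
\end{enumerate}
\end{remark}

\paragraph{Systems with a statistical rotation symmetry.}
Suppose that there is a unitary that rotates $\x$ by an angle different from $0$ and $\pi$, up to a translation, and that preserves the law of $H_{\la,m,\mu}$ for all $m,\mu$. Individual samples need have no symmetry.

\begin{corollary}\label{cor:rot}
In this case \eqref{main} holds with $Q(h_\eta)$ replaced by the identity. In particular,
\[
\sigma(\eta;0)=\tfrac1{16}+\tfrac12(\sigma^++\sigma^-)\,\Asym+O\big((\la+\eta)^{1/200}\big)
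\]
throughout the window \eqref{window}.
\end{corollary}

\begin{proof}
The matrix $\sigma(\eta;0)$ commutes with the rotation, so its symmetric part is a scalar. By \eqref{main}, $Q(h_\eta)$ is within $C(\la+\eta)^{1/200}$ of a scalar. It is also positive with unit determinant.
\end{proof}

\section{Examples}\label{sec:ex}

\subsection{The Haldane model with a random potential}
Take the Haldane model \cite{Ha} with non-overlapping bands, at a point of one of its critical lines other than the two graphene points. Let $B$ be the staggered potential, and add a potential that is independent and uniform in $[-\la,\la]$ at each site of the honeycomb lattice. The assumptions hold, and the law is invariant under rotations by $2\pi/3$. By Corollary \ref{cor:rot}, at the dressed critical point and for $e^{-c/\la^2}\le\eta\le1$,
\[
\sigma(\eta;0)=\begin{pmatrix}\frac1{16}&\pm\frac1{4\pi}\\[2pt]\mp\frac1{4\pi}&\frac1{16}\end{pmatrix}+O\big((\la+\eta)^{1/200}\big).
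\]
These are the values found in \cite{GJMP,FGR} for the interacting model without disorder.

\subsection{A tilted cone: lack of universality}
Let $\Lambda=\mathbb Z^2$, $M=2$, $\delta_j=0$, $B=\sigma_3$ and, for $0\le\zeta<1$,
\[
\hat H^0(k)=\zeta\sin k_1+\sigma_1\sin k_1+\sigma_2\sin k_2+\sigma_3(2-\cos k_1-\cos k_2).
\]
Let $V$ be a scalar on-site potential of variance $\Delta$. Here $h=\zeta k_1+\sigma_1k_1+\sigma_2k_2+\sigma_3m$, so $Q(h)=1$ and the clean longitudinal conductivity is $1/16$ in both directions. On the unit circle,
\[
h(k,0)^{-2}=\frac{1+\zeta^2k_1^2-2\zeta k_1(\sigma_1k_1+\sigma_2k_2)}{(1-\zeta^2k_1^2)^2}.
\]
Integration gives $\RR(1)=\varkappa(1-\zeta\sigma_1)$ with $\varkappa=\frac{\Delta}{2\pi}(1-\zeta^2)^{-3/2}$. By Theorem \ref{thm:run}, the two dressed velocities are $1-t\varkappa(1-\zeta^2)$ and $1-t\varkappa$, up to $O(\eps t+\la^{1/2})$. Therefore
\[
16\,\sigma_{11}(\eta;0)=1+\big(\varkappa\zeta^2+O(\eps)\big)t+o(1),\qquad 16\,\sigma_{22}(\eta;0)=1-\big(\varkappa\zeta^2+O(\eps)\big)t+o(1),
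\]
as $\la+\eta\to0$. For $\zeta\neq0$ and small $\eps$, the longitudinal conductivities are thus renormalized by an amount that stays finite as $\la\to0$ at fixed $t$. Their product is not renormalized.

For $\zeta=0$ one finds $\RR(\sigma_3)=-\varkappa\sigma_3$, hence $w(h_\eta)=1-(\Delta/\pi+O(\eps))t+O(\la^{1/2})$. The transition then broadens logarithmically.

\section{Proof of the main theorem}\label{sec:proof}

The proof has four parts.
\begin{enumerate}
\item We set up a multiscale decomposition on an exponentially large torus and control it with high probability (Subsections \ref{ss:setup}--\ref{ss:ind}).
\item We locate the critical point and bound the density of states (Subsections \ref{ss:crit}--\ref{ss:dos}).
\item We use this bound to treat the high frequencies and the plateaus (Subsection \ref{ss:uv}).
\item We reduce the low frequencies to a free Dirac fermion (Subsections \ref{ss:ir}--\ref{ss:end}).
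\end{enumerate}
The constants $C,c$ depend only on $H^0$, $B$, the positions, the $b_a$ and the law of $v_0$. The parameter $\eps_0$ is chosen small in terms of these constants, and then $\la_0$ is chosen small in terms of $\eps$.

\subsection{The multiscale decomposition}\label{ss:setup}

Both theorems are covariant under orientation-preserving linear changes of coordinates, so we may take $\Lambda=\mathbb Z^2$. After conjugating by $e^{ik_F\cdot\x}$ we may take $k_F=0$. The disorder shifts the Fermi point, so we introduce, for $\theta=(q,m,\mu)\in\mathbb R^4$,
\[
H(\theta)=e^{-iq\cdot\x}H_{\la,m,\mu}\,e^{iq\cdot\x}.
\]
This is a covariant operator of finite range with the same conductivity as $H_{\la,m,\mu}$. We place it on the torus $(\mathbb Z/L\mathbb Z)^2$, where
\[
N=\lfloor\eps^4/\la^2\rfloor,\qquad L=4^N,
\]
and we write $H(\theta)=H^0+\V$. We always assume $|\theta|\le\eps^2$ and $\la\le\eps^2$. Translation-invariant operators are identified with their symbols, and $\|\cdot\|_p$ is the $\ell^p$ norm.

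Near $k=0$, let $\Pi(k)$ be the spectral projection of $\hat H^0(k)$ on the two crossing bands. Let $U(k)$ be an analytic isometry onto its range with $U(0)=U_0$, and put $D(k)=U(k)^\dg\hat H^0(k)U(k)=h(k,0)+O(|k|^2)$. Fix a small $\kappa>0$ such that these objects are defined, and $|D(k)^{-1}|\le C/|k|$, for $|k|\le8\kappa$. Fix a Gevrey function $\chi:\mathbb R^2\to[0,1]$ of order $3/2$, equal to $1$ for $|k|\le1$ and to $0$ for $|k|\ge2$. Set
\[
\kappa_j=2^{-j}\kappa,\qquad\chi_j=\chi(\cdot/\kappa_j),\qquad S_j=\chi_{j-2},\qquad g_j=(\chi_{j-1}-\chi_j)D^{-1}.
\]
Let $\EE_j$ be the space of $\mathbb C^2$-valued functions with Fourier support in $|k|\le4\kappa_j$. Then $S_j=1$ on $\EE_j$, the range of $S_j$ lies in $\EE_{j-1}$, and $g_j$ is supported in $\kappa_j\le|k|\le4\kappa_j$. From now on $U$ denotes the operator with symbol $S_0(k)U(k)$. The covariances $\Gamma_j=(H^0)^{-1}(1-\chi_j\Pi)$ have smooth symbols, and $\Gamma_j-\Gamma_{j-1}=Ug_jU^\dg$.

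We measure kernels on scale $2^j$ by
\[
|O|_j=\sup_{x,y}4^j\,\omega_j(x-y)\,|O(x,y)|,\qquad\omega_j(x)=\exp\sqrt{2^{-j}|x|}.
\]
The kernels of the cutoffs decay like $\exp(-c|2^{-j}x|^{2/3})$. Hence $|\Gamma_0|_0$, $|U|_0$, $|\chi_j|_j$, $|S_j|_j$ and $2^{-j}|g_j|_j$ are all bounded by $C$. Also $|\V|_0\le C(\la+|\theta|)$.

The following facts are elementary. One has $|OO'|_j\le C|O|_j|O'|_j$ and $\|O\|_{p\to p}\le C|O|_j$. If $O$ is translation invariant, its symbol satisfies $|\nabla^lO(k)|\le C2^{jl}|O|_j$ for $l\le2$.\footnote{Symbols are extended to all real $k$ by summing over $x\in[-L/2,L/2]^2$, with boundary points shared equally among their representatives. This preserves Hermiticity.} Finally, let $O\one$ be the function $x\mapsto\sum_yO(x,y)$, viewed also as a multiplication operator. Then
\begin{equation}\label{taylor}
|OS_j-(O\one)S_j|_j\le C2^{i-j}|O|_i\qquad(i<j),
\end{equation}
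and the same holds with $S_j^2$ in place of $S_j$. Indeed, the kernel on the left is $\sum_zO(x,z)\big(S_j(z,y)-S_j(x,y)\big)$, and the last factor is bounded by $C8^{-j}|x-z|\,\omega_j(x-z)/\omega_j(x-y)$.

\medskip
Whenever $\Phi_j=(1+\Gamma_j\V)^{-1}$ exists, we define
\[
\Psi_j=\Phi_jU,\qquad G_j=\Phi_j\Gamma_j,\qquad W_j=U^\dg\V\Psi_j,\qquad X_{j+1}=S_{j+1}W_jS_{j+1}.
\]
We call $\Psi_j$ the \emph{corrector} and $W_j$ the \emph{effective potential}. The operators $G_j$ and $W_j$ are self-adjoint. By a Neumann series, $\Phi_0$ exists, $|G_0|_0\le C$, and $|\Psi_0-U|_0+|W_0|_0\le C(\la+|\theta|)$.

\begin{definition}
Let $\Omega_0$ be the whole probability space. For $j\ge1$, let $\Omega_j$ be the subset of $\Omega_{j-1}$ on which
\begin{equation}\label{good}
|X_j|_j\le\eps2^{-j},\qquad\mathcal C_j(y):=\Big(\sum_{i=1}^j4^{i-j}\sum_{|x-y|\le2^j}|X_i\one(x)|^2\Big)^{1/2}\le\eps\quad\text{for all }y .
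\end{equation}
\end{definition}

These events are translation invariant. On $\Omega_j$, the operators
\[
\gamma_j=(1+g_jX_j)^{-1}g_j,\qquad T_j=-\gamma_jX_j
\]
satisfy $|\gamma_j|_j\le C2^j$ and $|T_j|_j\le C\eps$. The operator $\gamma_j$ is localized, on both sides, on the support of $g_j$. Since $g_jW_{j-1}g_j=g_jX_jg_j$, the operator $1+g_jW_{j-1}$ has inverse $1-\gamma_jW_{j-1}$. Moreover $1+\Gamma_j\V=(1+\Gamma_{j-1}\V)(1+\Psi_{j-1}g_jU^\dg\V)$. Therefore $\Phi_j$ exists on $\Omega_j$, the definition can be iterated, and
\begin{equation}\label{rec}
G_j=G_{j-1}+\Psi_{j-1}\gamma_j\Psi_{j-1}^\dg,\qquad W_j=W_{j-1}-W_{j-1}\gamma_jW_{j-1},\qquad g_jW_j=\gamma_jW_{j-1}.
\end{equation}
With $g_{i,n}=(\chi_i-\chi_n)D^{-1}$, the resolvent identity gives, for $i\le n$,
\begin{equation}\label{semi}
\Psi_n=\Psi_i(1-g_{i,n}W_n),\qquad W_n=W_i(1-g_{i,n}W_n).
\end{equation}
From $H^0\Gamma_n=1-U\chi_nU^\dg$ and $H^0U=UD$ we obtain
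\begin{equation}\label{fesh}
H(\theta)G_n=1-U\chi_n\Psi_n^\dg,\qquad H(\theta)\Psi_n=U(D+\chi_nW_n).
\end{equation}
If a tilde refers to a second perturbation $\tilde\V$, then
\begin{equation}\label{diff}
W_n-\tilde W_n=\Psi_n^\dg(\V-\tilde\V)\tilde\Psi_n,\qquad\Psi_n-\tilde\Psi_n=-G_n(\V-\tilde\V)\tilde\Psi_n .
\end{equation}

\subsection{Bounds on the correctors}

The point of the next lemma is that its constants do not depend on $n$. Write $\psi_x$ for the column $\Psi_nS_{n+1}\delta_x$, and let $\varphi_x=\omega_{n+1}(\cdot-x)^{5/4}$.

\begin{lemma}\label{lem:corr}
On $\Omega_n$, for $n\le N$,
\begin{equation}\label{col}
\|\varphi_x\psi_x\|_4\le C2^{-3n/2},\qquad\|\varphi_x(\psi_x-US_{n+1}\delta_x)\|_4\le C\eps2^{-3n/2}.
\end{equation}
Consequently, for $4/3\le p\le4$,
\begin{equation}\label{opb}
\|(\Psi_n-U)S_{n+1}\|_{p\to p}\le C\eps,\qquad\|G_n\|_{p\to p}\le C2^n,\qquad L^{-2}\Tr|G_n|^3\le C2^n.
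\end{equation}
\end{lemma}

\begin{proof}
For $n=0$ the bounds follow from those on $\Psi_0$ and $G_0$, so let $n\ge1$. Given $u\in\EE_n$, put $u_i=u-g_{i,n}W_nu$ and $\xi=u_0-u$. By \eqref{semi}, $\Psi_nu=\Psi_0(u+\xi)$. Since $u_i\in\EE_i$, Eqs.~\eqref{semi} and \eqref{rec} give
\[
u_{i-1}-u_i=-g_iW_nu=-g_iW_iu_i=T_iu_i .
\]
For $1\le i<n$ we have $\chi_i(\chi_0-\chi_n)=\chi_i-\chi_n$, so that $u_i=u+\chi_i\xi$. Also $\chi_iu=u$ for $i\le n-2$. Summing over $i$, with $T_0=0$,
\begin{equation}\label{fix}
\xi=\Theta(u+\xi)+T_nu+T_{n-1}(1-\chi_{n-1})u,\qquad\Theta=\sum_{i=1}^{n-1}T_i\chi_i .
\end{equation}
Lemma \ref{lem:para}, which is where the second condition in \eqref{good} is used, gives $\|\Theta\|_{4\to4}\le C\eps$.

Next we insert the weight $\varphi=\varphi_x$. We have $|\varphi(z)/\varphi(z')-1|\le se^s$ with $s=\frac54(2^{-n-1}|z-z'|)^{1/2}$, and $\frac54<\sqrt2$. Schur's test then gives $\|\varphi O\varphi^{-1}-O\|_{4\to4}\le C2^{(i-n)/2}|O|_i$ for $i\le n$. This is summable in $i$, so $\|\varphi\Theta\varphi^{-1}\|_{4\to4}\le C\eps$. The last two terms of \eqref{fix} are bounded in the same way. For small $\eps$ we conclude that
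\begin{equation}\label{xi}
\|\varphi\xi\|_4\le C\eps\|\varphi u\|_4,\qquad\text{for }\varphi=\varphi_x\text{ and for }\varphi=1.
\end{equation}
Taking $u=S_{n+1}\delta_x$, for which $\|\varphi_xu\|_4\le C2^{-3n/2}$, proves \eqref{col}.

Now let $O$ be any operator whose columns satisfy $\|\omega_{n+1}(\cdot-x)O\delta_x\|_4\le a2^{-3n/2}$. On a square $q$ of side $2^n$, H\"older's inequality gives, for $1\le p\le4$,
\[
\|Of\|_{\ell^p(q)}\le Ca|q|^{1/p}\,4^{-n}\sum_x\frac{|f(x)|}{\omega_{n+1}(\dist(x,q))}.
\]
Summing over the squares of a partition, we get
\begin{equation}\label{colop}
\|O\|_{p\to p}\le Ca .
\end{equation}
This proves the first bound in \eqref{opb}. For the other two, use \eqref{rec} and $\gamma_j=S_j\gamma_jS_j$. The $j$-th term of $G_n$ has norm at most $C2^j$ on $\ell^p$, and rank at most $CL^24^{-j}$.
\end{proof}

We now estimate the dependence on the disorder. If $\V,\tilde\V$ correspond to configurations $v,\tilde v$ with the same $\theta$, then
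\begin{equation}\label{loc}
|\langle f,(\V-\tilde\V)f'\rangle|\le C\la\sum_z|v_z-\tilde v_z|\,\langle f\rangle_z\langle f'\rangle_z,
\end{equation}
where $\langle f\rangle_z$ is the maximum of $|f|$ over a ball of fixed radius around $z$. Apply this to the first identity in \eqref{diff}, use H\"older's inequality with exponents $2,4,4$, and use \eqref{col}. Since $\varphi_x(z)\varphi_y(z)\ge\omega_j(x-y)\,\omega_j(z-x)^{1/4}$ for $j=n+1$, we obtain, for $v,\tilde v\in\Omega_{j-1}$,
\begin{equation}\label{lip}
|X_j(x,y)-\tilde X_j(x,y)|\le\frac{C\la8^{-j}}{\omega_j(x-y)}\Big(\sum_z\frac{|v_z-\tilde v_z|^2}{\omega_j(z-x)^{1/2}}\Big)^{1/2}.
\end{equation}
Summing over $y$, squaring and summing over $x$ gives $\|X_j\one-\tilde X_j\one\|_2\le C\la\|v-\tilde v\|_2$. Hence
\begin{equation}\label{lipC}
\mathcal C_j(y)\text{ is $C\la$-Lipschitz on }\Omega_{j-1},\text{ uniformly in }j .
\end{equation}

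Write $\E_\Omega$ for the expectation conditioned on $\Omega$. If $\PP(\Omega)\ge\frac12$ and $F$ is $a$-Lipschitz on $\Omega$, then
\begin{equation}\label{conc}
\PP\big(\Omega\cap\{|F-\E_\Omega F|>sa\}\big)\le Ce^{-cs^2}.
\end{equation}
To see this, extend each real component of $F$ to an $a$-Lipschitz function on the whole space and apply \eqref{herbst}. The mean of the extension differs from $\E_\Omega F$ by at most $Ca$. No convexity of $\Omega$ is needed.

\subsection{The induction over scales}\label{ss:ind}

Provided that $\PP(\Omega_{j-1})\ge\frac12$, we define
\[
\bar X_j=\E_{\Omega_{j-1}}X_j,\qquad X_j'=X_j-\bar X_j,\qquad\nu_j(\theta)=\bar X_j(k=0).
\]
The operator $\bar X_j$ is translation invariant. The Hermitian $2\times2$ matrix $\nu_j$ is the relevant part of the effective potential. By \eqref{lip} and \eqref{conc}, for every event $\Omega\subset\Omega_{j-1}$ of probability at least $\frac12$,
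\begin{equation}\label{mom}
\big(\E_\Omega|X_j'(x,y)|^4\big)^{1/4}\le C\la8^{-j}/\omega_j(x-y).
\end{equation}
We say that $\theta$ is \emph{$n$-admissible} if $|\theta|\le\eps^2$ and $|\nu_j(\theta)|\le\eps^22^{-j}$ for $1\le j\le n$. The following proposition shows, inductively, that the $\nu_j$ in this definition exist.

\begin{proposition}\label{prop:ind}
If $1\le n\le N$ and $\theta$ is $n$-admissible, then
\[
\PP(\Omega_n^c)\le nL^{-51}\le L^{-50},\qquad|\nu_{n+1}-\nu_n|\le C_0\la^22^{-n}.
\]
\end{proposition}

\begin{proof}
Assume the claim for all smaller $n$. In particular,
\begin{equation}\label{back}
|\nu_j|\le|\nu_n|+C\la^22^{-j}\qquad(j\le n).
\end{equation}

\emph{The mean.} By \eqref{rec}, $X_n=S_nW_0S_n-\sum_{i<n}S_nX_i\gamma_iX_iS_n$. For $i\le n-3$ we have $g_iS_n=0$, hence $\gamma_i\bar X_iS_n=0$ and $S_n\bar X_i\gamma_i=0$. For these $i$ we may therefore replace both factors $X_i$ by $X_i'$. Taking the expectation on $\Omega_{n-1}$ gives $\bar X_n=S_n^2\sum_{i=0}^{n-1}O_i$, with translation-invariant operators $O_i$. We have $|O_0|_0\le C\eps^2$. For $1\le i\le n-3$, Eq.~\eqref{mom} gives $|O_i|_i\le C\la^22^{-i}$. For the remaining (at most two) values of $i$, Eq.~\eqref{good} gives $|O_i|_i\le C\eps^22^{-i}$. Since $\nu_n=\sum_iO_i(k=0)$, Eq.~\eqref{taylor} yields
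\[
|\bar X_n-\nu_nS_n^2|_n\le C(\eps^2+n\la^2)2^{-n}.
\]
As $n\la^2\le\eps^4$, it follows that $|\bar X_n|_n\le C\eps^22^{-n}\le\frac\eps22^{-n}$.

\emph{The fluctuations.} By \eqref{lip}, \eqref{conc} and a union bound over $x,y$, we have $|X_n'|_n\le\frac\eps22^{-n}$ on $\Omega_{n-1}$, outside a set of probability $CL^4e^{-c\eps^2/\la^2}$.

\emph{The Carleson condition.} Since $X_i\one=\nu_i+X_i'\one$, Eqs.~\eqref{mom} and \eqref{back} give
\[
\E_{\Omega_{n-1}}\mathcal C_n(y)^2\le C\sum_{i\le n}\big(4^i|\nu_i|^2+\la^2\big)\le C(\eps^4+n\la^2)\le\eps^2/4 .
\]
By \eqref{lipC} and \eqref{conc}, $\max_y\mathcal C_n(y)\le\eps$ on $\Omega_{n-1}$, outside a set of probability $CL^2e^{-c\eps^2/\la^2}$. Since $\eps^2/\la^2\ge N/\eps^2$, the two exceptional sets have total probability at most $L^{-51}$ when $\eps$ is small.

\emph{The flow.} The operator $\gamma_n$ annihilates constants on both sides. By \eqref{rec}, $\nu_{n+1}-\nu_n$ is therefore the symbol at $k=0$ of $\E_{\Omega_n}(X_n'-X_n'\gamma_nX_n')$. By \eqref{mom}, the second term is at most $C\la^22^{-n}$. The first has zero mean on $\Omega_{n-1}$, so by Cauchy--Schwarz it is at most $C\la2^{-n}L^{-25}\le C\la^22^{-n}$.
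\end{proof}

\subsection{The critical point}\label{ss:crit}

\begin{proposition}\label{prop:crit}
There is an $N$-admissible $\theta_c=(q_c,m_c,\mu_c)$ such that $|\theta_c|\le C\la^2$ and $|\nu_j(\theta_c)|\le C\la^22^{-j}$ for all $j\le N$.
\end{proposition}

\begin{proof}
By Assumption \ref{as:H}, $\mathcal L(q,m,\mu)=h(q,m)-\mu$ is an isomorphism from $\mathbb R^4$ onto the Hermitian $2\times2$ matrices. Suppose that $\theta$ and $\tilde\theta$ are both $(j-1)$-admissible. On the intersection of their events $\Omega_{j-1}$, apply the first identity in \eqref{diff} to constant functions. By \eqref{opb}, both correctors may be replaced by $U$, up to $O(\eps)$. Moreover,
\[
H(\tilde\theta)-H(\theta)=(\tilde q-q)\cdot\partial H^0+(\tilde m-m)B-(\tilde\mu-\mu)+O(\eps^2|\tilde\theta-\theta|).
\]
The positions $\delta_j$ contribute to $\partial H^0$ through a commutator with $H^0$, which vanishes between $U_0^\dg$ and $U_0$. Since $X_j$ is bounded on $\Omega_{j-1}$, changing the conditioning costs $O(L^{-50})$. Hence
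\begin{equation}\label{newton}
\nu_j(\tilde\theta)-\nu_j(\theta)=\mathcal L(\tilde\theta-\theta)+O\big(\eps|\tilde\theta-\theta|+L^{-50}\big).
\end{equation}

We construct $n$-admissible $\theta_n$ with $|\nu_n(\theta_n)|\le C_1\la^22^{-n}$. Since $\E V=0$, we can take $\theta_1=0$ if $C_1$ is large. Given $\theta_n$ with $n<N$, put $\theta_{n+1}=\theta_n-\mathcal L^{-1}\nu_n(\theta_n)$. The steps are summable, so $|\theta_{n+1}|\le CC_1\la^2$. By \eqref{back}, \eqref{newton} and induction on $j\le n$, we get $|\nu_j(\theta_{n+1})|\le CC_1\la^22^{-j}$. Thus $\theta_{n+1}$ is $n$-admissible. For $j=n$ the linear term in \eqref{newton} cancels $\nu_n(\theta_n)$, and Proposition \ref{prop:ind} gives
\[
|\nu_{n+1}(\theta_{n+1})|\le(C\eps C_1+1+C_0)\la^22^{-n}\le C_1\la^22^{-n-1},
\]
if $C_1\ge4(C_0+1)$ and $\eps$ is small. Take $\theta_c=\theta_N$ and use \eqref{back}.
\end{proof}

From now on $\theta=\theta_c$, $H=H(\theta_c)$ and $\Omega=\Omega_N$. The symbols $B$ and $V$ denote the conjugates of the original operators by $e^{iq_c\cdot\x}$. We write $H_m=H+mB$ and $G(s)=(H_m-is)^{-1}$.

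We shall pass between the torus and the infinite lattice by polynomial approximation. For polynomials of degree at most $cL$ in our finite-range operators, $\T$ coincides with $\E L^{-2}\Tr$. With this degree, a smooth bump function of width $E$ is approximated uniformly on the spectrum up to $C(EL)^{-100}$. The resolvent at $is$ is approximated up to $C|s|^{-1}e^{-c|s|L}$, for $|s|\le1$. We only use $E,|s|\ge c2^{-N}=cL^{-1/2}$, and then both errors are $O(L^{-50})$.

\subsection{The density of states}\label{ss:dos}

\begin{lemma}\label{lem:dos}
There is $m_0>0$ such that, for $|m|\le m_0$, for $E,|s|\ge2^{-N}$ and for $p=3,4$,
\[
\T\,1_{[-E,E]}(H_m)\le CE^2,\qquad\T|G(s)|^p\le C\min\{(|s|+|m|)^{2-p},|s|^{-p}\}.
\]
\end{lemma}

\begin{proof}
We work first on the torus and on $\Omega$. The adjoint of the first identity in \eqref{fesh} reads
\begin{equation}\label{repr}
u=G_nHu+\Psi_n\chi_nU^\dg u .
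\end{equation}
By \eqref{opb}, if $C2^n(E+|m|)<1$ then $\chi_nU^\dg$ is injective on the spectral subspace of $H_m$ for $[-E,E]$. The rank of $\chi_n$ is at most $CL^24^{-n}$. Choosing the largest such $n\le N$ shows that $H_m$ has at most $CL^2(E+|m|)^2$ eigenvalues in $[-E,E]$, for $E\ge2^{-N}$. (If there is no such $n$, this is trivial.)

Next we show that $H_m$ has no eigenvalue $E$ with $|E|\le c|m|$, if $2^{-N}\le|m|\le m_0$. Let $\eps_1\le\kappa/2$ be a small constant, let $m_0=\eps_1/2$, and suppose $\eps\le\eps_1^2$. Choose $n$ with $\eps_12^{-n-1}<|m|\le\eps_12^{-n}$; then $1\le n<N$. Put $Y=mB-E$ and suppose $(H+Y)u=0$. Let $f$ be the restriction of $U^\dg u$ to frequencies in $\supp\chi_n$. By \eqref{repr} and \eqref{opb}, $\|u-U\chi_nf\|_2\le C\eps_1\|f\|_2$. For $f'$ with frequencies in $\supp\chi_n$, Eqs.~\eqref{fesh} and \eqref{good} give
\[
0=\langle(H+Y)\Psi_nf',u\rangle=\langle(D+\chi_nU^\dg YU)f',f\rangle+O\big(\eps_1|m|\,\|f'\|_2\|f\|_2\big).
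\]
On $\supp\chi_n$, the symbol of $D+\chi_nU^\dg YU$ is $h(k,\chi_nm)-\chi_nE+O\big(|k|^2+(|k|+\la^2)|m|\big)$. Where $\chi_n\neq1$ we have $|k|\ge\kappa_n\ge|m|$. By Assumption \ref{as:H}, the symbol therefore has an inverse bounded by $C/|m|$, provided that $\kappa$, $\eps_1$ and $c$ are small. Taking for $f'$ this inverse applied to $f$ gives $f=0$, hence $u=0$.

Using $\PP(\Omega^c)\le L^{-50}$ and polynomial approximation, we get, in infinite volume,
\[
\T1_{[-E,E]}(H_m)\le C(E+|m|)^2\quad(E\ge2^{-N}),\qquad\T1_{[-c|m|,c|m|]}(H_m)\le CL^{-50}\quad(|m|\ge2^{-N}).
\]
These two bounds imply the first claim. They imply the second by integration of $|E-is|^{-p}$.
\end{proof}

\subsection{High frequencies and the plateaus}\label{ss:uv}

Fix $\eta$ in the window \eqref{window}, and set
\[
K=\lfloor(\la+\eta)^{-1/200}\rfloor,\qquad\tau=\frac{\eta}{2\pi K}.
\]
We may assume that $K$ is larger than any given constant. Otherwise $\eta\ge c$, all terms of \eqref{main} are bounded, $t\le C\la^2$, and both theorems hold with $h_\eta=h$. By \eqref{window}, $\tau\ge2^{-N}$ for small $\la$.

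The parameter $\tau$ is an auxiliary temperature. Sums over $s$ run over $\pi\tau(2\mathbb Z+1)$. With $J_j=\partial_jH_m$, let
\[
I_{ij}(s,\eta;m)=i\,\T\big(G(s)J_iG(s+\eta)G(s)J_j\big).
\]
By Lemma \ref{lem:mats}, $\tau\sum_sI$ is the right side of \eqref{kubo} with $P$ replaced by $f(H_m)$, where $f(E)=(1+e^{E/\tau})^{-1}$. The replacement costs at most $C\eta^{-2}\T|P-f(H_m)|$, and $\T|P-f(H_m)|\le C\tau^2$ by Lemma \ref{lem:dos}. Thus
\begin{equation}\label{sum}
\sigma(\eta;m)=\re\,\tau\sum_sI(s,\eta;m)+O(K^{-2}).
\end{equation}

\begin{lemma}\label{lem:uv}
\begin{enumerate}
\item[(i)] There is a real number $\beta$, independent of $m$, such that for $|m|\le K\eta$,
\[
\re\,\tau\sum_{|s|>K^2\eta}I(s,\eta;m)=\beta\,\Asym+O(K^{-1}).
\]
\item[(ii)] For $\eta\le|m|\le m_0$, one has $\sigma(\eta;m)=\sigma^{\sgn m}\Asym+O(\eta/|m|+K^{-2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the resolvent identity, H\"older's inequality for $\T$ and Lemma \ref{lem:dos},
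\begin{equation}\label{Ibd}
|I(s,\eta;m)-I(s,0;m)|\le\frac{C\eta}{(|s|+|m|)^2}\qquad\text{if }|s|\ge2\eta\text{ or }|m|\ge\eta .
\end{equation}
In the same way, $|\partial_mI(s,0;m)|\le Cs^{-2}$ and $|\partial_sI(s,0;m)|\le C(|s|+|m|)^{-2}$. So the sum in (i) changes by $O(K^{-1})$ if we set $\eta=m=0$ in the summand. Taking adjoints gives $I_{ij}(-s,0;m)=-\overline{I_{ji}(s,0;m)}$. Hence the real part of any sum of $I(s,0;m)$ over a symmetric set of $s$ is an antisymmetric matrix. This proves (i).

For (ii), the same bounds and \eqref{sum} give $\sigma(\eta;m)=\mathfrak c(H_m)\Asym+O(\eta/|m|+K^{-2})$, where
\[
\mathfrak c(H_m)=\frac1{4\pi}\re\int_{|s|>\pi\tau}(I_{12}-I_{21})(s,0;m)\,ds .
\]
We use the classical fact that this is the integral of a closed form. Let $H_u$ be a smooth family of covariant finite-range operators, let $G=(H_u-is)^{-1}$, and let $\vartheta=G\,d(G^{-1})$, where $d$ comprises the commuting derivations $\partial_u,\partial_s,\partial_1,\partial_2$. Then $d\vartheta=-\vartheta^2$, so $d\T(\vartheta^3)=-\T(\vartheta^4)=0$ by cyclicity. Since $\T\circ\partial_j=0$, this identity reads
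\[
\partial_u(I_{12}-I_{21})=\partial_s\,\T\big(G\,\partial_uH_u\,[GJ_1,GJ_2]\big).
\]
Integrate over $|s|>\pi\tau$, and use $G(s)-G(-s)=2isG(s)G(-s)$. This gives
\[
|\partial_u\mathfrak c(H_u)|\le C\tau\,\T|G(\pi\tau)|^4 .
\]
First move the mass from $m$ to $m_0\sgn m$. By Lemma \ref{lem:dos}, $\mathfrak c$ changes by $O(\tau/|m|)$. Then interpolate linearly to $H^0+m_0(\sgn m)B$. The two operators differ by $O(\la)$ in norm, so there is a gap of order one along this path, and $\mathfrak c$ changes by $O(\tau)$. For the clean gapped operator, the integral defining $\mathfrak c$, extended to all $s\in\mathbb R$, is the Kubo formula for $\sigma^{\sgn m}$. The extension costs $O(\tau)$.
\end{proof}

\subsection{Reduction to a Dirac Hamiltonian}\label{ss:ir}

Choose $n$ such that $\rho=2^{-n}$ lies in $[K^{30}\tau,2K^{30}\tau)$. Then $1\le n<N$ and $\rho\le K^{-170}$. Abbreviate $\Psi=\Psi_n$, $S=S_{n+1}$ and $X=X_{n+1}$, and put $\tn O_p=(\E_\Omega L^{-2}\Tr|O|^p)^{1/p}$.

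In this subsection $J_i=\partial_iH$ is the current at $m=0$. For $Y\in\{1,B,J_1,J_2\}$ let
\[
Y_{\rm eff}=S\Psi^\dg Y\Psi S,\qquad\bar Y=\E_\Omega Y_{\rm eff},
\]
and let $Y_0$ be, respectively, $1$, $B_0$, $\partial_{k_1}h$, $\partial_{k_2}h$. We define
\begin{equation}\label{heta}
Z=\bar1(0),\qquad\alpha_i=\partial_{k_i}(D+\bar X)(0),\qquad h_\eta(k,m)=Z^{-1/2}\big(\alpha\cdot k+m\bar B(0)\big)Z^{-1/2}.
\end{equation}

\begin{lemma}\label{lem:vert}
On $\Omega$ we have $|Y_{\rm eff}|_{n+1}\le C$. Moreover $\tn{Y_{\rm eff}-\bar Y}_2\le C\la^{1/2}\rho$, $\bar Y(0)=Y_0+O(\eps)$, and the following Ward identity holds:
\begin{equation}\label{ward}
\bar J_i(0)=\alpha_i+O(\la^{1/2}).
\end{equation}
In particular, $h_\eta$ is a cone and $\|h_\eta-h\|\le C\eps$.
\end{lemma}

\begin{proof}
The kernel of $Y_{\rm eff}$ is $\langle\psi_x,Y\psi_y\rangle$. The first bound follows from \eqref{col} and H\"older's inequality, and $\bar Y(0)=Y_0+O(\eps)$ follows from \eqref{opb}. By \eqref{diff} and \eqref{loc},
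\[
|\langle\psi_x-\tilde\psi_x,Y\psi_y\rangle|\le C\la\|v-\tilde v\|_2\,\|\tilde\psi_x\|_4\,\|G_nY\psi_y\|_4\le C\la4^{-n}\|v-\tilde v\|_2 .
\]
The variation of $\psi_y$ is bounded in the same way, and that of $Y$ itself is smaller. By \eqref{conc} and the first bound, the variance of the kernel is at most $C16^{-n}\min\{\la^2,\omega_{n+1}(x-y)^{-2}\}\le C\la16^{-n}/\omega_{n+1}(x-y)$. Summing over $y$ gives the bound in $\tn\cdot_2$.

For \eqref{ward}, take $q\in\frac{2\pi}L\mathbb Z$ with $\la^{1/2}\rho\le q\le2\la^{1/2}\rho$, and let $\mathsf u=e^{iq\x_i}$. Let $\phi_0=L^{-1}$ and $\phi_q=L^{-1}e^{iqx_i}$ be the normalized plane waves, viewed as isometries defined on $\mathbb C^2$. We compute
\[
\mathsf m=(\Psi\phi_q)^\dg(H\mathsf u-\mathsf uH)\Psi\phi_0
\]
in two ways. First, $H\mathsf u-\mathsf uH=\mathsf u(qJ_i+O(q^2))$. Also $\mathsf u^{-1}\Psi\phi_q-\Psi\phi_0=L^{-1}\sum_x(e^{iqx_i}\mathsf u^{-1}-1)\psi_x$, which has norm $O(q/\rho)$ by \eqref{col} and \eqref{colop}. Therefore
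\[
\E_\Omega\mathsf m=q\bar J_i(0)+O(q^2/\rho).
\]
Second, by \eqref{fesh}, $H\Psi\phi_k=U\phi_k(D+\bar X)(k)+U\chi_nX'\phi_k$ for both plane waves. By \eqref{mom}, $\E_\Omega\|X'\phi_k\|\le C\la\rho$. By Proposition \ref{prop:crit}, $(D+\bar X)(0)=O(\la^2\rho)$, and so the symbol at the momentum of $\phi_q$ is $q\alpha_i+O(\la^2\rho+q^2/\rho)$. Finally, $\Psi=U-\Gamma_n\V\Psi$ and $U_0^\dg\Gamma_n(0)=0$, so that $(U\phi_0)^\dg\Psi\phi_0=1$. Hence $(U\phi_q)^\dg\mathsf u\Psi\phi_0=1+O(q)$. Altogether,
\[
\E_\Omega\mathsf m=q\alpha_i+O(q^2/\rho+\la\rho).
\]
Dividing by $q$ gives \eqref{ward}.
\end{proof}

Let $G^D(s)=(h_\eta(k,m)-is)^{-1}$ and $j_i=\partial_{k_i}h_\eta$, and define
\[
I^D_{ij}(s,\eta;m)=i\int_{\mathbb R^2}\frac{dk}{(2\pi)^2}\tr\big(G^D(s)\,j_i\,G^D(s+\eta)G^D(s)\,j_j\big).
\]

\begin{proposition}\label{prop:dirac}
For $|m|\le K\eta$ and $|s|\le K^2\eta$, one has $|I(s,\eta;m)-I^D(s,\eta;m)|\le CK^{-4}/\tau$.
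\end{proposition}

\begin{proof}
Replacing $\partial_iH_m$ by $J_i$ costs $C|m|/\tau$, by Lemma \ref{lem:dos}. Passing to the torus and conditioning on $\Omega$ costs $CL^{-50}\tau^{-3}$. Both errors are negligible.

\emph{Step 1: the resolvent.} The following applies equally to $s$ and to $s+\eta$. Let $Y=mB-is$, so that $\|Y\|\le CK^3\tau$. Put $F=X+mB_{\rm eff}-is1_{\rm eff}$ and $\bar F=\bar X+m\bar B-is\bar1$. By \eqref{good}, \eqref{mom} and Lemma \ref{lem:vert}, $\|F-\bar F\|\le C\rho$ and $\tn{F-\bar F}_2^2\le C\la\rho^4$. Hence $\tn{F-\bar F}_3^3\le C\la\rho^5$.

Let $A_s(k)=Z^{1/2}(h_\eta(k,m)-is)Z^{1/2}$, so that $|A_s(k)^{-1}|\le C/(|k|+\tau)$. On $\supp\chi_n$, Taylor's formula gives
\[
(D+\chi_n\bar F)(k)=A_s(k)+O\big(\la^2\rho+K^{-27}|k|+(\eps+\rho)|k|^2/\rho\big).
\]
The error is a small fraction of $|k|+\tau$. So $\bar G(s)=(D+\chi_n\bar F)^{-1}\chi_n$ is well defined, and for all $k$,
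\begin{equation}\label{Gbar}
|\bar G(s)(k)|\le\frac C{|k|+\tau},\qquad|\bar G(s)(k)-A_s(k)^{-1}|\le C\,\frac{K^{-27}+|k|/\rho}{|k|+\tau}.
\end{equation}

Write $G=G(s)=(H+Y)^{-1}$ and $\bar G=\bar G(s)$. The first identity in \eqref{fesh} gives
\begin{equation}\label{G1}
G=(1-GY)G_n+GU\chi_n\Psi^\dg .
\end{equation}
The second gives $\Psi f=GU(D+\chi_nX)f+GY\Psi f$, for $f$ with frequencies in $\supp\chi_n$. Inserting \eqref{G1} in the last term, we find $\Psi f=GU(D+\chi_nF)f+(1-GY)G_nY\Psi f$. Take $f$ in the range of $\bar G$, solve for $GU\chi_n$, and substitute in \eqref{G1}. The result is the exact identity
\[
G-\Psi\bar G\Psi^\dg=(1-GY)\,G_n\,(1-Y\Psi\bar G\Psi^\dg)-GU\chi_n(F-\bar F)\bar G\Psi^\dg .
\]
We have $\|G\|+\|\bar G\|\le C/\tau$ and, by \eqref{opb}, $\tn{G_n}_3\le C\rho^{-1/3}$. Since $\la\le K^{-200}$, it follows that
\[
\tn{G-\Psi\bar G\Psi^\dg}_3\le C\big(K^6+\la^{1/3}K^{60}\big)\rho^{-1/3}\le CK^{-4}\tau^{-1/3}.
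\]
Moreover $\tn{\Psi\bar G\Psi^\dg}_3\le C\tau^{-1/3}$, by \eqref{Gbar}.

\emph{Step 2: the vertices.} By Step 1 and H\"older's inequality, up to $O(K^{-4}/\tau)$ the quantity $I_{ij}$ equals
\[
i\,\E_\Omega L^{-2}\Tr\big(\bar G(s)\,(J_i)_{\rm eff}\,\bar G(s+\eta)\,1_{\rm eff}\,\bar G(s)\,(J_j)_{\rm eff}\big).
\]
Each $Y_{\rm eff}-\bar Y$ has rank at most $CL^2\rho^2$, so $\tn{Y_{\rm eff}-\bar Y}_1\le C\la^{1/2}\rho^2$. Replacing the three vertices by their means thus costs $C\la^{1/2}\rho^2\tau^{-3}\le CK^{-40}/\tau$.

\emph{Step 3: linearization.} What remains is a sum over $k$. By Lemma \ref{lem:vert}, $\bar1(k)=Z+O(|k|/\rho)$ and $\bar J_i(k)=\alpha_i+O(\la^{1/2}+|k|/\rho)$. By \eqref{Gbar}, replacing $\bar G,\bar1,\bar J_i$ by $A_s^{-1},Z,\alpha_i$ costs at most
\[
C\int_{\mathbb R^2}\frac{\min\{1,K^{-27}+|k|/\rho\}}{(|k|+\tau)^3}\,dk\le\frac{CK^{-27}}\tau .
\]
Replacing the sum by an integral costs $C/(L\tau^2)\le C2^{-N}/\tau$. The factors $Z^{\pm1/2}$ cancel inside the trace, and we obtain $I^D_{ij}$.
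\end{proof}

\subsection{Computation of the conductivity matrix}\label{ss:end}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $|m|\le K\eta$. There are at most $CK^3$ frequencies with $|s|\le K^2\eta$. Therefore \eqref{sum}, Lemma \ref{lem:uv}(i), Proposition \ref{prop:dirac} and Lemma \ref{lem:int} give
\[
\sigma(\eta;m)=\mathfrak s(y)\,Q(h_\eta)+\Big(\beta+\frac{\varsigma}{4\pi}\,\mathfrak h(y)\Big)\Asym+O(K^{-1}),
\]
where $\varsigma\in\{\pm1\}$ and $\beta$ do not depend on $m$. At $m=\pm K\eta$, comparison with Lemma \ref{lem:uv}(ii) shows that $\beta\pm\frac\varsigma{4\pi}=\sigma^\pm+O(K^{-1})$. Hence
\[
\beta=\frac{\sigma^++\sigma^-}2+O(K^{-1}),\qquad\frac\varsigma{4\pi}=\frac{\sigma^+-\sigma^-}2+O(K^{-1}).
\]
This proves \eqref{main} for $|m|\le K\eta$. For $K\eta\le|m|\le m_0$, both $\sigma(\eta;m)$ and the claimed expression equal $\sigma^{\sgn m}\Asym+O(K^{-1})$, by Lemma \ref{lem:uv}(ii) and \eqref{scal}.
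\end{proof}

\section{The drift of the cone}\label{sec:run}

\begin{proof}[Proof of Theorem \ref{thm:run}]
We keep the notation of Subsection \ref{ss:ir}. For a random function $f$ on the torus, let $\av f_p=(\E_\Omega L^{-2}\sum_x|f(x)|^p)^{1/p}$. Apply the construction in the proof of Lemma \ref{lem:corr} to the constant $u=\one$, column by column. Then $\Psi\one=\Psi_0(\one+\xi)$. By \eqref{semi},
\[
\xi=-\sum_{i=1}^ng_iX_iu_{i-1},\qquad u_0-\one=\xi,\qquad u_i-\one=\chi_i\xi\quad(1\le i<n).
\]
By \eqref{xi}, $\av{u_i-\one}_4\le C\eps$.

Let $X_i^{(1)}=\la S_iU^\dg VUS_i$. By the second bound in \eqref{col}, $X_i-X_i^{(1)}$ satisfies \eqref{lip} with an additional factor $C\eps$. The mean of $X_i^{(1)}$ on $\Omega_{i-1}$ is negligible, because $\E V=0$ and $\PP(\Omega_{i-1}^c)\le L^{-50}$. So $X_i'-X_i^{(1)}$ satisfies \eqref{mom} with an additional factor $C\eps$. Now write
\[
g_iX_iu_{i-1}=g_iX_i^{(1)}\one+g_i(X_i'-X_i^{(1)})\one+g_iX_i'(u_{i-1}-\one)+g_i\bar X_i(u_{i-1}-\one).
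\]
By H\"older's inequality, the second and third terms are $O(\eps\la)$ in $\av\cdot_2$. The fourth is a Fourier multiplier of norm $O(\eps)$ applied to $\xi$. All four terms, and this multiplier, are supported in the frequency annulus of $g_i$. These annuli have bounded overlap, so Plancherel's theorem gives
\[
\av{\xi-\xi^{(1)}}_2\le C\eps\big(\la\sqrt n+\av\xi_2\big),\qquad\xi^{(1)}=-\la\,g_{0,n}U^\dg VU\one .
\]
Since $\av{\xi^{(1)}}_2\le C\la\sqrt n$, we conclude that $\av{\xi-\xi^{(1)}}_2\le C\eps\la\sqrt n$.

Let $Y\in\{1,B,J_1,J_2\}$, and let $Y^0$ be the corresponding operator at $\la=0$, $\theta=0$. We have $\|Y-Y^0\|+\|\Psi_0-U\|\le C\la$, and $\xi$ has no zero mode. Hence
\[
\bar Y(0)=Y_0+\E_\Omega L^{-2}\big\langle\xi^{(1)},U^\dg Y^0U\,\xi^{(1)}\big\rangle+O(\eps\la^2n+\la).
\]
The conditioning can be dropped at negligible cost. By the independence of the $v_x$, the middle term equals
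\[
\la^2L^{-2}\sum_k(\chi_0-\chi_n)^2(k)\Big(\E\big[\mathfrak v\,h(k,0)^{-1}Y_0\,h(k,0)^{-1}\mathfrak v\big]+O\big(|k|^{-1}+\la^2|k|^{-2}\big)\Big),
\]
which is $\la^2\log(1/\rho)\,\RR(Y_0)+O(\la^2)$. Since $\log(1/\rho)=\log(1/\eta)+O(\log(1/\la))$, we obtain
\[
\bar Y(0)=Y_0+t\,\RR(Y_0)+O(\eps t+\la^{1/2}).
\]
For $Y=J_i$, the integrand in \eqref{Rdef} involves $h^{-1}(\partial_{k_i}h)h^{-1}=-\partial_{k_i}(h^{-1})$. This is a derivative of a function homogeneous of degree $-1$, so its integral over the unit circle vanishes. By \eqref{ward}, $\alpha_i=\partial_{k_i}h+O(\eps t+\la^{1/2})$. Inserting these expansions in \eqref{heta}, and using $t\le\eps$, proves the theorem.
\end{proof}

\appendix
\section{Technical results}\label{app}

\subsection{The paraproduct}

Let $\mathsf M$ be the Hardy--Littlewood maximal operator on the torus. We use three classical estimates \cite{St}. They hold on $(\mathbb Z/L\mathbb Z)^2$ with constants independent of $L$, since their proofs use only Plancherel's theorem and Calder\'on--Zygmund theory for a doubling measure.
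\begin{enumerate}
\item[(a)] \emph{Littlewood--Paley.} If $F_i$ has frequencies in $\kappa_i\le|k|\le4\kappa_i$, then $\|\sum F_i\|_4\le C\|(\sum|F_i|^2)^{1/2}\|_4$. Also $\|(\sum_l|(\chi_{l-1}-\chi_l)f|^2)^{1/2}\|_4\le C\|f\|_4$.
\item[(b)] \emph{Fefferman--Stein.} One has $\|(\sum(\mathsf Mf_l)^2)^{1/2}\|_4\le C\|(\sum|f_l|^2)^{1/2}\|_4$.
\item[(c)] \emph{Carleson.} If $\beta_q\ge0$ are indexed by dyadic squares, and $\sum_{q\subset q_0}\beta_q|q|\le a|q_0|$ for every dyadic square $q_0$, then $\sum_q\beta_q|q|\min_qF\le a\sum_xF(x)$ for all $F\ge0$.
\end{enumerate}

\begin{lemma}\label{lem:para}
On $\Omega_n$, the operator $\Theta=\sum_{i<n}T_i\chi_i$ satisfies $\|\Theta\|_{4\to4}\le C\eps$.
\end{lemma}

\begin{proof}
By (a), it suffices to bound the square function of $T_i\chi_if$. We split $T_i=(T_i\one)+R_i$.

Put $f_l=(\chi_{l-1}-\chi_l)f$ for $l\le n$, and $f_{n+1}=\chi_nf$. Then $\chi_if=\sum_{l>i}f_l$ and $S_lf_l=f_l$. By \eqref{taylor}, $|R_i\chi_if|\le C\eps\sum_{l>i}2^{i-l}\mathsf Mf_l$ pointwise. By Young's inequality in $l$, then (b), then (a), the square function of $R_i\chi_if$ has $\ell^4$ norm at most $C\eps\|f\|_4$.

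For a dyadic square $q$ of side $2^i$ with $1\le i<n$, put $\beta_q=\max_q|T_i\one|^2$. For all other squares put $\beta_q=0$. Since $T_i\one=-\gamma_iX_i\one$ and $|\gamma_i|_i\le C2^i$, Cauchy--Schwarz gives
\[
\beta_q\le C\sum_x\frac{|X_i\one(x)|^2}{\omega_i(\dist(x,q))}.
\]
If $q_0$ has side $2^l$ with $1\le l\le n$, it follows that
\[
\sum_{q\subset q_0}\beta_q|q|\le C\sum_{i\le l}4^i\sum_x\frac{|X_i\one(x)|^2}{\omega_l(\dist(x,q_0))^{1/2}}\le C4^l\max_y\mathcal C_l(y)^2\le C\eps^2|q_0| .
\]
For larger $q_0$ the same bound follows by subdivision. Now let $F\ge0$ with $\|F\|_2=1$. On a square $q$ of side $2^i$ we have $|\chi_if|\le C\min_q\mathsf Mf$ and $\sum_qF\le C|q|\min_q\mathsf MF$. By (c),
\[
\sum_{i,x}|T_i\one|^2|\chi_if|^2F\le C\sum_q\beta_q|q|\min_q\big[(\mathsf Mf)^2\,\mathsf MF\big]\le C\eps^2\|\mathsf Mf\|_4^2\|\mathsf MF\|_2\le C\eps^2\|f\|_4^2 .
\]
By duality, the square function of $(T_i\one)\chi_if$ also has $\ell^4$ norm at most $C\eps\|f\|_4$.
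\end{proof}

\subsection{The Matsubara representation}

\begin{lemma}\label{lem:mats}
Let $f(E)=(1+e^{E/\tau})^{-1}$, let $\eta>0$ be a multiple of $2\pi\tau$, and let $G(s)=(H-is)^{-1}$. With $P$ replaced by $f(H)$, the right side of \eqref{kubo} equals
\[
i\tau\sum_s\T\big(G(s)J_iG(s+\eta)G(s)J_j\big)=-\int\frac{f(E)-f(E')}{E-E'}\,\frac{\mathsf m_{ij}(dE,dE')}{\eta-i(E-E')},
\]
where $\mathsf m_{ij}(dE,dE')=\T\big(1_{dE}(H)J_i1_{dE'}(H)J_j\big)$.
\end{lemma}

\begin{proof}
We have $f(E)=\frac12-\tau\sum_s(E-is)^{-1}$, with symmetric summation, and $f(E'-i\eta)=f(E')$. Hence
\begin{equation}\label{ff}
\frac{f(E)-f(E')}{E-E'+i\eta}=\tau\sum_s\frac1{(E-is)(E'-is-i\eta)},
\end{equation}
and the same holds for $\eta=0$. The time integral in \eqref{kubo}, including the factor $-i$, is the integral of \eqref{ff} against $\mathsf m_{ij}$. The first term in \eqref{kubo} is $-\T(J_i\,\partial_jf(H))=-\tau\sum_s\T(G(s)J_iG(s)J_j)$. This is minus the same integral at $\eta=0$. Adding the two terms, and using $G(s+\eta)-G(s)=i\eta G(s+\eta)G(s)$, gives both expressions.
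\end{proof}

\subsection{The Dirac integral}

\begin{lemma}\label{lem:int}
There is a sign $\varsigma$, depending only on $h_\eta$, such that for $|m|\le K\eta$,
\[
\tau\sum_{|s|\le K^2\eta}I^D(s,\eta;m)=\mathfrak s(y)\,Q(h_\eta)+\frac\varsigma{4\pi}\,\mathfrak h(y)\,\Asym+O(K^{-1}).
\]
\end{lemma}

\begin{proof}
For $|s|>K^2\eta$, the integrand of $I^D$ differs from its value at $\eta=m=0$ by at most $C(\eta+|m|)(|s|+|k|)^{-4}$. That value is odd under $(s,k)\to(-s,-k)$. So, up to $O(K^{-1})$, we may sum over all $s$ at fixed $k$, and then integrate over a large disk centered at the origin.

At fixed $k$, the sum over $s$ is given by the formula of Lemma \ref{lem:mats} for the $2\times2$ matrix $h_\eta(k,m)$. Since $\pm E_\pm\ge c|k|$, replacing $f$ by a step function costs at most
\[
\frac C\eta\int_{\mathbb R^2}e^{-c|k|/\tau}\big(\tau^{-1}+|k|^{-1}\big)\,dk\le\frac{C\tau}\eta=O(K^{-1}).
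\]
Only the interband terms remain, and the scalar part $d_0$ of $h_\eta$ drops out of them. With $\mathsf n=d/|d|$ and derivatives taken in $k$, they add up to
\[
\frac{\eta|d|\,\partial_i\mathsf n\cdot\partial_j\mathsf n\pm2|d|^2\,\mathsf n\cdot(\partial_i\mathsf n\times\partial_j\mathsf n)}{\eta^2+4|d|^2},
\]
with a fixed sign. This is integrable in $k$. Change variables to $p=A(k-mk_*)$. Up to an orthogonal transformation, $d=(p_1,p_2,wm)$. In these variables the angular average of $\partial_i\mathsf n\cdot\partial_j\mathsf n$ is $\delta_{ij}(|d|^2+w^2m^2)/(2|d|^4)$, and $\mathsf n\cdot(\partial_1\mathsf n\times\partial_2\mathsf n)=\pm wm/|d|^3$. With $r=|d|$, the coefficients of $Q(h_\eta)$ and of $\pm\Asym$ are therefore
\[
\frac\eta{4\pi}\int_{w|m|}^\infty\frac{1+w^2m^2/r^2}{\eta^2+4r^2}\,dr=\mathfrak s(y),\qquad\frac{wm}\pi\int_{w|m|}^\infty\frac{dr}{\eta^2+4r^2}=\frac{\mathfrak h(y)}{4\pi}.\qedhere
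\]
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{TKNN} D.~J.~Thouless, M.~Kohmoto, M.~P.~Nightingale, M.~den Nijs, \emph{Quantized Hall conductance in a two-dimensional periodic potential}, Phys. Rev. Lett. \textbf{49} (1982), 405.
\bibitem{BES} J.~Bellissard, A.~van Elst, H.~Schulz-Baldes, \emph{The noncommutative geometry of the quantum Hall effect}, J. Math. Phys. \textbf{35} (1994), 5373.
\bibitem{AG} M.~Aizenman, G.~M.~Graf, \emph{Localization bounds for an electron gas}, J. Phys. A \textbf{31} (1998), 6783.
\bibitem{HM} M.~B.~Hastings, S.~Michalakis, \emph{Quantization of Hall conductance for interacting electrons on a torus}, Commun. Math. Phys. \textbf{334} (2015), 433.
\bibitem{GMP17} A.~Giuliani, V.~Mastropietro, M.~Porta, \emph{Universality of the Hall conductivity in interacting electron systems}, Commun. Math. Phys. \textbf{349} (2017), 1107.
\bibitem{Dr} A.~Drouot, \emph{Ubiquity of conical points in topological insulators}, J. \'Ec. polytech. Math. \textbf{8} (2021), 507.
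\bibitem{FMG} S.~Fabbri, G.~Marcelli, A.~Giuliani, \emph{The conductivity matrix at the topological phase transition}, arXiv:2609.03832.
\bibitem{MPP} G.~Marcelli, L.~Pigozzi, M.~Porta, \emph{Longitudinal conductivity at integer quantum Hall transitions} (2026).
\bibitem{Ha} F.~D.~M.~Haldane, \emph{Model for a quantum Hall effect without Landau levels}, Phys. Rev. Lett. \textbf{61} (1988), 2015.
\bibitem{GJMP} A.~Giuliani, I.~Jauslin, V.~Mastropietro, M.~Porta, \emph{Topological phase transitions and universality in the Haldane--Hubbard model}, arXiv:1605.07407.
\bibitem{GMP20} A.~Giuliani, V.~Mastropietro, M.~Porta, \emph{Quantization of the interacting Hall conductivity in the critical regime}, arXiv:1803.11213.
\bibitem{FGR} S.~Fabbri, A.~Giuliani, R.~Reuvers, \emph{Universality of the topological phase transition in the interacting Haldane model}, arXiv:2504.00853.
\bibitem{LFSG} A.~W.~W.~Ludwig, M.~P.~A.~Fisher, R.~Shankar, G.~Grinstein, \emph{Integer quantum Hall transition: an alternative approach and exact results}, Phys. Rev. B \textbf{50} (1994), 7526.
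\bibitem{Ma13} V.~Mastropietro, \emph{Universality, exponents and anomaly cancellation in disordered Dirac fermions}, arXiv:1306.4023.
\bibitem{AFP} G.~Antinucci, L.~Fresta, M.~Porta, \emph{A supersymmetric hierarchical model for weakly disordered 3d semimetals}, Ann. Henri Poincar\'e \textbf{21} (2020), 3499.
\bibitem{Ma20} V.~Mastropietro, \emph{Stability of Weyl semimetals with quasiperiodic disorder}, arXiv:2003.01499.
\bibitem{OAI} OpenAI, \emph{Quenched SLE$_3$ limits for general weak random-bond Ising models}, preprint (2026), github.com/openai/math.
\bibitem{GR} S.~Gabriel, T.~Rosati, \emph{Fluctuations in the weakly coupled 4D Anderson Hamiltonian}, arXiv:2602.22509.
\bibitem{DS} Y.~Deng, H.~Shen, \emph{The four-dimensional Anderson model: a case study for critical SPDEs}, arXiv:2607.10105.
\bibitem{BCFS} V.~Bach, T.~Chen, J.~Fr\"ohlich, I.~M.~Sigal, \emph{Smooth Feshbach map and operator-theoretic renormalization group methods}, J. Funct. Anal. \textbf{203} (2003), 44.
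\bibitem{GO} A.~Gloria, F.~Otto, \emph{An optimal variance estimate in stochastic homogenization of discrete elliptic equations}, Ann. Probab. \textbf{39} (2011), 779.
\bibitem{BDH} A.~Black, R.~Drogin, F.~Hern\'andez, \emph{Self-consistent equations and quantum diffusion for the Anderson model}, preprint (2025).
\bibitem{DJ} G.~David, J.-L.~Journ\'e, \emph{A boundedness criterion for generalized Calder\'on--Zygmund operators}, Ann. of Math. \textbf{120} (1984), 371.
\bibitem{Le} M.~Ledoux, \emph{The Concentration of Measure Phenomenon}, American Mathematical Society, 2001, Chapter 5.
\bibitem{St} E.~M.~Stein, \emph{Harmonic Analysis: Real-Variable Methods, Orthogonality, and Oscillatory Integrals}, Princeton University Press, 1993.
\end{thebibliography}

\end{document}
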